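\documentclass[reqno]{amsproc}
\usepackage{amssymb,amsmath,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\osc}{osc}
\newcommand{\ARC}{\dim_{\mathrm{ARC}}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[Spaces carrying diffusions with fast volume growth]{A geometric characterization of spaces carrying diffusions with fast volume growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the compact metric spaces that are quasisymmetric to a geodesic Ahlfors regular space carrying a diffusion with sub-Gaussian heat kernel estimates and spectral dimension greater than two. The condition is that the combinatorial $2$-modulus between balls diverges uniformly. We also determine, up to one endpoint, all spectral dimensions greater than two that occur in a conformal gauge. No symmetry, self-similarity or Dirichlet form is assumed. As an application, every combinatorially $Q$-Loewner space with $Q>2$ has such uniformizations with volume growth exponent arbitrarily close to $Q$ and walk dimension arbitrarily close to $2$. Its conformal dimension is the supremum of their spectral dimensions.
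\end{abstract}

\maketitle

\section*{Contents}
1. Introduction

2. Thickness

3. Regular weights

4. Resetting the constants

5. From weights to diffusions

6. Applications

References

\section{Introduction}

This paper asks which metric spaces can carry a well behaved diffusion whose volume grows faster than its time scale. We answer this question up to quasisymmetric changes of the metric. The main part of the work is the construction of such a diffusion from a purely geometric hypothesis.

The model behaviour is that of Brownian motion on the Sierpi\'nski gasket and on Sierpi\'nski carpets \cite{BP,BB,Bar98}. There one has a geodesic metric $\theta$, an Ahlfors $\alpha$-regular measure $m$, and a heat kernel that satisfies
\begin{equation}\label{e:HK}
\begin{split}
p_t(x,y)&\ge \frac{c_1}{m(B_\theta(x,t^{1/\beta}))}\exp\Bigl(-c_2\bigl(\theta(x,y)^\beta/t\bigr)^{\frac1{\beta-1}}\Bigr),\\
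p_t(x,y)&\le \frac{c_3}{m(B_\theta(x,t^{1/\beta}))}\exp\Bigl(-c_4\bigl(\theta(x,y)^\beta/t\bigr)^{\frac1{\beta-1}}\Bigr)
\end{split}
\end{equation}
for all $x,y$ and all $t>0$. The exponent $\beta\ge2$ is the \emph{walk dimension}, and $d_s=2\alpha/\beta$ is the \emph{spectral dimension}. When $d_s<2$, points have positive capacity and effective resistance is a metric. This tool is lost in the regime $d_s\ge2$ of \emph{fast volume growth}.

Our starting point is a theorem of Jaschek and Murugan \cite{JM}. They showed that volume doubling, a Poincar\'e inequality, a capacity upper bound and fast volume growth force annuli to be connected. By Mackay's theorem \cite{Mac}, the conformal dimension then exceeds one. They were motivated by the conjecture of Grigor'yan, Hu and Lau \cite{GHL} that the first three conditions characterize sub-Gaussian estimates, which has since been proved by Eriksson-Bique \cite{EB26}. That result decides whether a given Dirichlet form satisfies such estimates. It leaves open which spaces possess such a form, and hence what the full geometric content of fast volume growth is.

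We recall some related work. The classical constructions of diffusions on infinitely ramified spaces rely on symmetry, or on matching upper and lower conductance bounds for graph approximations \cite{BB,KZ,Kig23,MS}. Every pair with $2\le\beta\le\alpha+1$ occurs on some space built for the purpose \cite{Bar04,Mur}. Kajino and Murugan \cite{KM} start from a diffusion satisfying the elliptic Harnack inequality, and bring its walk dimension close to $2$ by a time change and a quasisymmetric change of metric. Their measure need not be Ahlfors regular. Kigami \cite{Kig20} and Sasaya \cite{Sas} proved inequalities showing that a spectral dimension which is at least two is at most the conformal dimension. Our results give a converse to these inequalities.

\subsection{Main results}

Throughout, $(X,d)$ is a compact, connected, doubling metric space of diameter $1$. We write $B(x,r)$ for open balls and $B(E,r)=\{x:d(x,E)<r\}$. The \emph{conformal gauge} $\mathcal J(X,d)$ is the set of metrics $\theta$ on $X$ that are quasisymmetric to $d$. This means that $\theta(x,y)/\theta(x,z)\le\eta(d(x,y)/d(x,z))$ for some homeomorphism $\eta$ of $[0,\infty)$ and all $x,y,z$ with $x\ne z$. A measure is \emph{Ahlfors $\alpha$-regular} if balls of radius $r$ have measure comparable to $r^\alpha$, for $r$ up to the diameter. The \emph{Ahlfors regular conformal dimension} $\ARC(X,d)$ is the infimum of all $\alpha$ for which some metric in $\mathcal J(X,d)$ admits such a measure; see \cite{Hei,MT}.

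For $t>0$, fix a maximal $t$-separated set $V_t\subset X$, and write $u\sim v$ if $u,v\in V_t$ and $0<d(u,v)\le3t$. A \emph{$t$-path} is a path $\gamma=(v_0,\dots,v_k)$ in this graph. For $\rho:V_t\to[0,\infty)$, put $\ell_\rho(\gamma)=\sum_i\rho(v_i)$.

\begin{definition}[Thickness]
For $E,F,U\subset X$ and $p>1$, let $\Mod_{p,t}(E,F;U)$ be the infimum of $\sum_v\rho(v)^p$ over all $\rho$ such that $\ell_\rho(\gamma)\ge1$ for every $t$-path in $U$ from $E$ to $F$. Such $\rho$ are called \emph{admissible}. We say that $X$ is \emph{$p$-thick} if there exists $A_0\ge2$ with the following property. For all $\eta\in(0,1/4]$ and $M>0$ there is $L$ such that
\[
\Mod_{p,t}\bigl(B(x,\eta r),B(y,\eta r);B(x,A_0r)\bigr)\ge M
\quad\text{whenever } r=d(x,y)\ge Lt.
\]
We set $Q_*(X,d)=\sup\{p>1: X\text{ is $p$-thick}\}$, with $\sup\emptyset=1$.
\end{definition}

Admissible functions can be truncated at $1$, so $X$ is $p$-thick for all $1<p<Q_*$.

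An \emph{MMD space} $(X,\theta,m,\mathcal E,\mathcal F)$ consists of a metric $\theta$, a Radon measure $m$ of full support, and a strongly local regular Dirichlet form on $L^2(m)$ \cite{FOT}. The energy measure of $f$ is denoted by $\Gamma(f)$. Let $\Psi$ be an increasing homeomorphism of $(0,\infty)$ such that, for $r\le R$, the ratio $\Psi(R)/\Psi(r)$ lies between constant multiples of two positive powers of $R/r$.

\begin{definition}[Analytic conditions]
The following conditions are required to hold for some $C,A>1$ and all $\theta$-balls $B$ of radius $r$:
\begin{align*}
m(2B)&\le C\,m(B),\tag*{(VD)}\\
\int_B(f-f_B)^2\,dm&\le C\,\Psi(r)\,\Gamma(f)(AB)\quad(f\in\mathcal F),\tag*{PI$(\Psi)$}\\
\operatorname{Cap}(B,(AB)^c)&\le C\,m(B)/\Psi(r)\quad(Ar<\diam_\theta X),\tag*{cap$(\Psi)_\le$}\\
\Psi(\lambda r)/\Psi(r)&\le C\,m(\lambda B)/m(B)\quad(r\le\lambda r<\diam_\theta X).\tag*{FVG$(\Psi)$}
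\end{align*}
Here $f_B$ is the mean of $f$ on $B$. The capacity $\operatorname{Cap}(E,F)$ is the infimum of $\mathcal E(f,f)$ over functions equal to $1$ near $\overline E$ and to $0$ near $\overline F$.
\end{definition}

These are the hypotheses of \cite{JM}. If $m$ is Ahlfors $\alpha$-regular and \eqref{e:HK} holds, then the first three hold with $\Psi(r)=r^\beta$, and so does $\mathrm{FVG}(\Psi^{d_s/2})$. We first give the geometric implication of these conditions.

\begin{theorem}\label{t:nec}
Let $d_s\ge2$ and $\theta\in\mathcal J(X,d)$. Suppose that $(X,\theta,m,\mathcal E,\mathcal F)$ is an MMD space satisfying \textup{(VD)}, $\mathrm{PI}(\Psi)$, $\mathrm{cap}(\Psi)_\le$ and $\mathrm{FVG}(\Psi^{d_s/2})$. Then
\[
d_s\le Q_*(X,d)\le\ARC(X,d).
\]
\end{theorem}

Our main result is the converse. We say that a pair $(\alpha,\beta)$ is \emph{realized} on $(X,d)$ if there is an MMD space $(X,\theta,m,\mathcal E,\mathcal F)$ such that $\theta\in\mathcal J(X,d)$ is geodesic, $m$ is Ahlfors $\alpha$-regular for $\theta$, and the heat kernel is continuous and satisfies \eqref{e:HK}.

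\begin{theorem}\label{t:main}
Every pair of positive numbers $(\alpha,\beta)$ with
\begin{equation}\label{e:range}
2<2\alpha/\beta<Q_*(X,d)\qquad\text{and}\qquad\alpha-\beta+2>\ARC(X,d)
\end{equation}
is realized on $(X,d)$.
\end{theorem}

For a fixed value of $2\alpha/\beta>2$, the second condition holds for all large $\beta$. The two theorems therefore lead to a characterization.

\begin{corollary}\label{c:char}
The following are equivalent.
\begin{enumerate}
\item[(a)] $X$ is $2$-thick.
\item[(b)] Some pair $(\alpha,\beta)$ with $\alpha>\beta$ is realized on $(X,d)$.
\item[(c)] There are $\theta\in\mathcal J(X,d)$, $\Psi$, $\eps>0$ and an MMD space $(X,\theta,m,\mathcal E,\mathcal F)$ satisfying \textup{(VD)}, $\mathrm{PI}(\Psi)$, $\mathrm{cap}(\Psi)_\le$ and $\mathrm{FVG}(\Psi^{1+\eps})$.
\end{enumerate}
In this case $Q_*>2$, and the set of spectral dimensions of the pairs in \textup{(b)} is either $(2,Q_*)$ or $(2,Q_*]$.
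\end{corollary}

The combinatorial Loewner property of \cite{Kle,BK} is recalled in Section \ref{s:app}.

\begin{corollary}\label{c:clp}
Let $X$ be combinatorially $Q$-Loewner with $Q>2$. Then for every $\beta>2$ and every $\alpha$ in the non-empty interval $(Q+\beta-2,\,Q\beta/2)$, the pair $(\alpha,\beta)$ is realized on $(X,d)$. Moreover,
\[
\ARC(X,d)=Q=\sup\{2\alpha/\beta:(\alpha,\beta)\text{ is realized on }(X,d)\}.
\]
\end{corollary}

\begin{remark}
\begin{enumerate}
\item Corollary \ref{c:clp} applies to all compact Loewner spaces of dimension greater than two, and to the Menger sponge \cite{BK}, for which $Q\ge1+\log4/\log3$ \cite{MT}. For instance, every spectral dimension in $(2,3)$ is realized on the round $3$-sphere.
\item Every realized pair has $\alpha\ge\ARC(X,d)$ and $\beta\ge2$. Corollary \ref{c:clp} approaches both bounds with a single metric. The limiting pair $(Q,2)$ corresponds to a Loewner space. Kleiner \cite{Kle} conjectured that self-similar combinatorially Loewner spaces are quasisymmetric to Loewner spaces, and this was disproved in \cite{AEB}. Corollary \ref{c:clp} is an approximate form of that uniformization which holds whenever $Q>2$.
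\item The case $d_s=2$ of Theorem \ref{t:nec} shows that compact spaces satisfying the hypotheses of \cite{JM} have Ahlfors regular conformal dimension at least $2$.
\item We do not decide when the values $d_s=2$ and $d_s=Q_*$ are realized. We also do not claim that the second condition in \eqref{e:range} is necessary.
\end{enumerate}
\end{remark}

The idea of the proof is to put a single weight $W$ on a fine graph $V_\tau$, and to use three powers of $W$ as conductance, mass and length. As in \cite{KL,Car,KM}, the weight is a product with one factor for each scale. The difficulty is that every scale loses a constant in the comparison between the Poincar\'e inequality and the capacity bound, and these losses multiply. To remove them, we use thickness to embed two disjoint copies of the coarse graph in $X$ (Lemma \ref{l:net}). The edges of one copy are tuned to have conductance exactly one, and those of the other to have length one. This restores a fixed constant (Proposition \ref{p:reset}). The tuning makes a second, auxiliary constant large, but that constant decays again over the next few scales (Lemma \ref{l:tame}). We thus obtain uniform bounds, and the theorem of \cite{EB26} lets us pass to the limit.

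\section{Thickness}

Let $\pi_t:X\to V_t$ be a Borel nearest point map. For $F:V_t\to\mathbb R$, put $|\nabla F|(v)^2=\sum_{u\sim v}|F(u)-F(v)|^2$. We write $\|\cdot\|_{p,U}$ for the norm of $\ell^p(V_t\cap U)$. Fix $n$ such that
\begin{equation}\label{e:n}
\#(V_t\cap B(x,R))\lesssim(R/t)^n\quad\text{for all }x\in X,\ t\le R.
\end{equation}
Implicit constants never depend on locations, scales or functions. We use without comment that the balls $B(v,Ct)$, $v\in V_t$, have bounded overlap.

The space $X$ is \emph{linearly connected} if, for some $C_0\ge1$, any two distinct points $x,y$ lie in a continuum inside $B(x,C_0d(x,y))$. The image of a continuum under $\pi_t$ is connected in the graph. So after enlarging $C_0$, we then have for $t\le R$:
\begin{equation}\label{e:lc}
\begin{minipage}{0.82\textwidth}
any two points of $V_t\cap B(x,R)$ are joined by a $t$-path in $B(x,C_0R)$ with $\lesssim(R/t)^n$ vertices.
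\end{minipage}
\end{equation}

\begin{lemma}\label{l:lc}
If $X$ is $p$-thick, then $X$ is linearly connected and $p<n$.
\end{lemma}
\begin{proof}
Let $r=d(x,y)$ and $\eps>0$. Since the modulus is positive, there is a finite sequence from $x$ to $y$ in $B(x,A_0r)$ whose first and last steps are at most $r/4$, and whose other steps are at most $\eps$. Repeat this on the long steps. After finitely many rounds we have a sequence in $B(x,2A_0r)$ with all steps at most $\eps$. A Hausdorff limit as $\eps\to0$ is the required continuum. For the second claim, the function $Ct/r$ on $B(x,A_0r)$ is admissible, so the modulus is $\lesssim(r/t)^{n-p}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:nec}]
For a $d$-ball $B$, let $c(B)=m(B)/\Psi(\diam_\theta B)$. By quasisymmetry and connectedness, $B$ lies between two concentric $\theta$-balls with radii comparable to $\diam_\theta B$. Bounded dilates of these lie in a bounded dilate of $B$. Hence $m$ is doubling for $d$, and there is $A'\ge1$ such that
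\begin{equation}\label{e:var}
\frac1{m(B)}\int_B(f-f_B)^2\,dm\lesssim c(B)^{-1}\Gamma(f)(A'B).
\end{equation}
Also, every small ball $B$ has a cutoff function for $B\subset A'B$ with energy $\lesssim c(B)$. Dividing such cutoffs by their sum gives, for small $t$, a partition of unity $(\psi_v)_{v\in V_t}$. Here $\psi_v$ vanishes off $A'B_v$ and has energy $\lesssim c(B_v)$, where $B_v=B(v,t)$. By \cite[Corollary 3.4]{JM}, $(X,\theta)$ is linearly connected, and hence so is $(X,d)$.

Fix $\eta$ and $M$. Let $r=d(x,y)$, $B=B(x,2r)$ and $U=2A'B$. Suppose that $\rho$ is admissible for $(B(x,\eta r),B(y,\eta r);U)$ and $\sum\rho^p\le M$. We derive a contradiction when $t/r$ is small.

Put $F=0$ on $V_t\cap B(x,\eta r)$. For other $v\in V_t\cap U$, let $F(v)$ be the smaller of $1$ and the least $\rho$-length of a $t$-path in $U$ from $B(x,\eta r)$ to $v$. Then $|F(u)-F(v)|\le\rho(u)+\rho(v)$ for $u\sim v$ in $U$. The function $f=\sum_{v\in U} F(v)\psi_v$ is $0$ on $B(x,\eta r/2)$ and $1$ on $B(y,\eta r/2)$. Let $V'$ be the set of $v$ for which $B_v$ meets $A'B$. By \eqref{e:lc} and strong locality,
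\[
\Gamma(f)(B_v)\lesssim c(B_v)\bar\rho(v)^2\quad(v\in V'),\qquad\text{where }\bar\rho(v)=\max_{B(v,Ct)}\rho .
\]
We have $\sum\bar\rho^p\lesssim M$. Fast volume growth gives $c(B_v)/c(B)\lesssim(m(B_v)/m(B))^{1-2/d_s}$.

Suppose that $2<p<d_s$. Then \eqref{e:var} and H\"older's inequality give
\[
1\lesssim_\eta M^{2/p}\Bigl(\sum_{v\in V'}\bigl(m(B_v)/m(B)\bigr)^{\frac{1-2/d_s}{1-2/p}}\Bigr)^{1-2/p}.
\]
The inner exponent exceeds $1$. Since $m$ is doubling and $X$ is connected, $m(B_v)/m(B)\to0$ uniformly as $t/r\to0$. This is a contradiction, so $Q_*\ge d_s$ if $d_s>2$.

Now suppose that $1<p<d_s=2$, and let $\lambda,\delta>0$. There are $\lesssim M\lambda^{-p}$ points $v\in V'$ with $\bar\rho(v)>\lambda$. If $t/r$ is small, each of them has a cutoff function for $B_v\subset B(v,\delta r)$ with energy at most $\delta c(B)$. Indeed, as in \cite[Lemma 2.5]{JM}, the mean of $k$ cutoffs for disjoint concentric annuli has energy $\lesssim c(B)/k$. Let $g$ be the maximum of $f$ and these cutoffs. Then
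\[
\Gamma(g)(A'B)\lesssim c(B)(\lambda^{2-p}M+\delta M\lambda^{-p}).
\]
Moreover $g=1$ on $B(y,\eta r/2)$, and for small $\delta$ we have $g=0$ on at least half of the measure of $B(x,\eta r/2)$. Taking first $\lambda$ and then $\delta$ small contradicts \eqref{e:var}. So $Q_*\ge2$.

Finally, let $\theta'\in\mathcal J(X,d)$ be Ahlfors $\alpha$-regular. For any $A_0$, the function $\rho(v)=C\diam_{\theta'}B_v/\diam_{\theta'}B$ on $B(x,A_0r)$ is admissible, and $\sum\rho^\alpha\lesssim_{A_0}1$. Hence $Q_*\le\alpha$.
\end{proof}

Next we show that thickness improves itself to a quantitative statement. Fix a doubling measure $\mu$ on $X$ \cite[Chapter 13]{Hei}, and let $\mu_B$ be its normalized restriction to a ball $B$. By connectedness, there is $\kappa>0$ with $\mu_{B(x,r)}(B(y,t))\lesssim(t/r)^\kappa$ for $r\le4$ and $t>0$. Jensen's inequality gives, for any probability measure $\nu$ carried by a set $E$,
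\begin{equation}\label{e:jensen}
\int\|\rho\|_{p,B(x,R)}\,\nu(dx)\le\max_{v\in V_t}\nu(B(v,R))^{1/p}\,\|\rho\|_{p,B(E,R)}.
\end{equation}
Let $D^U_\rho(x,y)$ be the least $\rho$-length of a $t$-path in $U$ from $\pi_tx$ to $\pi_ty$. The idea of filling gaps by paths between smaller balls goes back to \cite{BoK}; see also \cite{BK,MS}.

\begin{proposition}\label{p:pencil}
Let $X$ be $p$-thick. There are $A_1\ge2$ and $\eps\in(0,1]$ such that for all $t\le r\le2$, all balls $B=B(z,r)$ and all $\rho:V_t\to[0,\infty)$,
\[
\sigma(z,r):=\iint D_\rho^{A_1B}(x,y)\,\mu_B(dx)\,\mu_B(dy)\lesssim(t/r)^\eps\|\rho\|_{p,A_1B}.
\]
\end{proposition}
\begin{proof}
Put $A_1=2C_0+4A_0+4$ and fix $t$. Let $P(r)$ be the least constant such that $\sigma(z,r)\le P(r)\|\rho\|_{p,B(z,A_1r)}$ for all $z$ and $\rho$. By \eqref{e:lc}, $P(r)\lesssim(r/t)^n$. We will find $L\ge2$ such that
\begin{equation}\label{e:rec}
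P(r)\le\tfrac12P^*\quad\text{for }r\ge Lt,\qquad\text{where }P^*=\sup\{P(r'):r/L\le r'\le r/2\}.
\end{equation}
The proposition then follows by induction, with $L^\eps=2$.

Let $\eta\le1/22$ be small, let $L$ be large depending on $\eta$, and put $t'=r/L$. The implicit constants below depend on neither $\eta$ nor $L$. We may assume that $\rho$ vanishes off $A_1B$ and that $\|\rho\|_p=1$. Write $D=D_\rho^{A_1B}$. When an argument of $D$ is a ball, we average over that ball with respect to $\mu$. The triangle inequality remains valid for these averages. Put
\[
B_x=B(x,\eta r),\qquad H(x)=\|\rho\|_{p,B(x,11A_1\eta r)}.
\]
We claim that for $x,y\in B$,
\begin{equation}\label{e:claim}
D(B_x,B_y)\lesssim P^*\bigl(\eta+H(x)+H(y)\bigr).
\end{equation}
If $d(x,y)\le10\eta r$, this follows from $D(B_x,B_y)\lesssim\sigma(x,11\eta r)$.

Suppose that $d(x,y)>10\eta r$. By thickness, $\Mod_{p,t'}(B_x,B_y;\frac12A_1B)\ge\eta^{-p}$ when $L$ is large. The function $v\mapsto\sigma(v,4t')$ on $V_{t'}$ has $\ell^p$ norm $\lesssim P^*$. So there is a $t'$-path $(v_i)$ in $\frac12A_1B$ from $B_x$ to $B_y$ with $\sum_i\sigma(v_i,4t')\lesssim\eta P^*$. Consequently
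\begin{equation}\label{e:mid}
D(B(v_i,t'),B(v_j,t'))\lesssim\eta P^*\quad\text{for all }i,j.
\end{equation}
Choose a radius uniformly at random in $[\eta r,2\eta r]$, and let $v$ be the first vertex of the path at least that far from $x$. For $R\ge t'$, the point $v$ lies in any given ball of radius $R$ with probability $\lesssim R/(\eta r)$. Passing through the balls $B(v,2^jt')$ and using \eqref{e:jensen}, we get
\[
\mathbb E\,D(B(v,t'),B_x)\lesssim\sum_j\mathbb E\,\sigma(v,2^jt')
\lesssim P^*H(x)\sum_j\Bigl(\frac{2^jt'}{\eta r}\Bigr)^{1/p}\lesssim P^*H(x),
\]
where the sums are over $j\ge1$ with $2^jt'\le8\eta r$. The same argument applies at $y$. Together with \eqref{e:mid}, this proves \eqref{e:claim}.

For $u\in V_{\eta r}$ such that $B_u$ meets $B$, we have
\[
\int_{B_u}D(x,B_x)\,\mu(dx)\lesssim\mu(B_u)\,\sigma(u,2\eta r)\le P^*\int_{B_u}H\,d\mu.
\]
Summing over $u$, and using \eqref{e:claim} and \eqref{e:jensen}, we obtain
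\[
\sigma(z,r)\lesssim P^*\Bigl(\eta+\int H\,d\mu_{2B}\Bigr)\lesssim P^*(\eta+\eta^{\kappa/p}).
\]
For small $\eta$ this gives \eqref{e:rec}.
\end{proof}

For $F:V_t\to\mathbb R$, put $F_{x,R}=\int F\circ\pi_t\,d\mu_{B(x,R)}$. Apply Proposition \ref{p:pencil} to $\rho=|\nabla F|$ and sum over dyadic radii. For $t\le R\le R'\le1$ and $d(x,y)\le R'$, this gives
\begin{align}
|F(\pi_tx)-F_{x,R}|&\lesssim\|\nabla F\|_{p,B(x,A_1R)},\label{e:av1}\\
|F_{x,R}-F_{y,R}|&\lesssim(t/R)^\eps\|\nabla F\|_{p,B(x,3A_1R')}.\label{e:av2}
\end{align}

When $p\ge2$, independent random paths tend to miss each other. This allows us to embed graphs in $X$. A \emph{network} at scale $r$ consists of points $x_u\in B(u,2r)$ for $u\in V_r$, together with continua $Y_{uv}$ (\emph{arms}) and $Z_{uv}=Z_{vu}$ (\emph{links}) for $u\sim v$. We require that $Y_{uv}$ contains $x_u$ and meets $Z_{uv}$.

\begin{lemma}\label{l:net}
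Let $X$ be $p$-thick with $p\ge2$. There are $A_2\ge4$ and $\delta\in(0,1)$ such that for every $r\le1/2$ there are two networks at scale $r$ with the following properties. In each network, $Y_{uv}\cup Z_{uv}\subset B(u,A_2r)$. Any two of the arms and links of the two networks are at distance at least $\delta r$, except for pairs $(Y_{uv},Y_{uv'})$ and $(Y_{uv},Z_{uv})$ in the same network.
\end{lemma}
\begin{proof}
Take two disjoint copies of the graph $V_r$, and subdivide each edge into three. The middle edges will give the links and the outer edges the arms. To each vertex of this graph attach an independent random point with law $\mu_{B(u,r)}$, where $u$ is the nearest original vertex in the graph.

Put $t=\delta r$. Consider one edge. Its two random points $\xi,\xi'$ have bounded densities with respect to $\mu_{B(u,4r)}$, for a suitable $u$. Consider all random self-avoiding $t$-paths $\gamma$ in $U=B(u,4A_1r)$ from $\pi_t\xi$ to $\pi_t\xi'$. Their occupation vectors $J(z)=\mathbb P(z\in\gamma)$ form a compact convex set. By Proposition \ref{p:pencil},
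\[
\min_J\langle J,\rho\rangle=\mathbb E\,D^U_\rho(\xi,\xi')\lesssim\delta^\eps\|\rho\|_p\quad\text{for all }\rho\ge0.
\]
By the minimax theorem, one of these random paths has $\|J\|_2\le\|J\|_{p/(p-1)}\lesssim\delta^\eps$.

Choose such a path for each edge, independently given the random points. The paths of two edges with no common vertex are then independent. By the Cauchy--Schwarz inequality, they come within distance $(6C_0+1)t$ with probability $\lesssim\delta^{2\eps}$. This event is impossible unless the two edges lie within distance $Cr$. So each possible event is independent of the family of all but boundedly many of the others. For small $\delta$, the Lov\'asz local lemma \cite{EL} gives an outcome in which none of them occurs. Finally, linear connectivity puts each path in a continuum inside its $3C_0t$-neighborhood.
\end{proof}

\section{Regular weights}\label{s:weights}

In Sections \ref{s:weights}--\ref{s:limit}, we assume that $X$ is $p$-thick with $p>2$. We fix $a>n-2$ and put
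\[
s=\frac p{p-2},\qquad A=100(A_2+C_0).
\]
Implicit constants may depend on these numbers. Fix a finest scale $\tau>0$. For a \emph{weight} $W:X\to(0,\infty)$, a function $f:V_\tau\to\mathbb R$, a set $U$ and a $\tau$-path $\gamma=(x_i)$, define
\begin{gather*}
\Gamma_W(f)(U)=\sum_{x\in V_\tau\cap U}W(x)|\nabla f|(x)^2,\\
M_W(U)=\sum_{x\in V_\tau\cap U}W(x)^s,\qquad\len_W(\gamma)=\sum_iW(x_i)^{1/a}.
\end{gather*}

The next definition says that balls of radius $r$ have conductance, mass and length of order one.

\begin{definition}[Regular and tame weights]
Let $\tau\le r\le1/2$ and $\Lambda,\Theta\ge1$. Suppose that for each $v\in V_r$ we are given a point $o_v\in V_\tau\cap B(v,4r)$ and a probability measure on $V_\tau\cap B(v,4r)$. Let $Tf(v)$ be the mean of $f$ for this measure. With these data, $W$ is \emph{$\Lambda$-regular at scale $r$} if the following hold for all $v\in V_r$.
\begin{enumerate}
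\item[(P)] $|\nabla Tf|(v)^2\le\Lambda\,\Gamma_W(f)(B(v,Ar))$ for all $f$.
\item[(C)] There is $\varphi_v:V_\tau\to[0,1]$, equal to $1$ on $B(v,r)$ and to $0$ off $B(v,Ar)$, with $\Gamma_W(\varphi_v)(X)\le\Lambda$.
\item[(M)] $\Lambda^{-1}\le M_W(B(v,Ar))\le\Lambda$.
\item[(D)] If $u\sim v$, then $o_u$ and $o_v$ are joined by a $\tau$-path in $B(v,Ar)$ with $\len_W\le\Lambda$. Every $\tau$-path whose endpoints are at distance at least $Ar$ has $\len_W\ge\Lambda^{-1}$.
\end{enumerate}
It is \emph{$\Theta$-tame at scale $r$} if the following hold for all $v\in V_r$.
\begin{enumerate}
\item[(T1)] For every $f$ there is $g_v:V_\tau\to[0,\infty)$, vanishing off $B(v,Ar)$, such that $g_v\ge|f-Tf(v)|$ on $B(v,r)$ and $\Gamma_W(g_v)(X)\le\Theta\,\Gamma_W(f)(B(v,Ar))$.
\item[(T2)] Every point of $V_\tau\cap B(v,r)$ is joined to $o_v$ by a $\tau$-path in $B(v,Ar)$ with $\len_W\le\Theta$.
\end{enumerate}
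\end{definition}

The \emph{trivial weight} is given by $\tau=r$, $W\equiv1$, $Tf=f$ and $o_v=v$. It is $C$-regular and $1$-tame, as one sees by taking $\varphi_v=1_{\{v\}}$ and $g_v=0$.

We record three consequences of $\Lambda$-regularity at a scale $t$. First, for $F:V_t\to\mathbb R$ put $SF=\sum_uF(u)\varphi_u/\sum_u\varphi_u$. Then $SF(x)$ is a mean of $F$ over $B(x,At)$. The denominator is at least $1$, and only boundedly many terms are non-zero near a given point. Hence
\begin{equation}\label{e:ext}
\Gamma_W(SF)(B(u,t))\lesssim\Lambda\,\osc(F;B(u,2At))^2 .
\end{equation}
Second, a $\tau$-path can be cut into pieces, each stopped when it first reaches distance $At$ from its starting point, and a remainder. So if the endpoints of $\gamma$ are at distance $R\ge At$, then
\begin{equation}\label{e:len}
\len_W(\gamma)\gtrsim R/(\Lambda t).
\end{equation}
Third, call $b:X\to(0,\infty)$ \emph{$t$-smooth} if $|\log b(x)-\log b(y)|\le d(x,y)/t$ for all $x,y$. Such a function is comparable to a constant on each ball of radius $Ct$. In particular,
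\begin{equation}\label{e:mass}
M_{bW}(U)\lesssim\Lambda\sum_{u\in V_t\cap B(U,t)}b(u)^s .
\end{equation}

We now fix some exponents. Choose $a'\in(n-2,a)$. Since $p<n$, we have $n/s<n-2<a'$. With $\eps$ as in Proposition \ref{p:pencil}, put
\begin{gather*}
\eps_1=\tfrac14\min\{\eps/2,\ a'-n/s\},\qquad\eps_2=\frac{\eps\eps_1}{4n},\\
\eps_0=\min\Bigl\{\eps_2,\ \frac{a'-n+2}2,\ \frac{1-a'/a}2,\ \frac1{4s}\Bigr\}.
\end{gather*}

\begin{definition}[Extension]
Let $\tau\le t$ and $r=Lt\le1/2$, with $L\ge4$. Let $(W,T,o)$ be data at scale $t$. Data $(wW,T',o')$ at scale $r$ are an \emph{extension} of them if $w$ is $t$-smooth,
\[
L^{-(n+1)a}\le w\le L^{-\eps_0},
\]
each $T'f(v)$ is a fixed weighted mean of $Tf$ over $V_t\cap B(v,3r)$, and each $o'_v$ equals $o_u$ for some $u\in V_t\cap B(v,3r)$.
\end{definition}

The following proposition is the main step. Its point is that $\Lambda_0$ does not depend on the constants of $W$.

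\begin{proposition}\label{p:reset}
There are $\Lambda_0$ and $L_0$ such that the following holds when $L=r/t\ge L_0$. If $W$ is $L^{\eps_0}$-regular and $L^{\eps_0}$-tame at scale $t$, then it has an extension which is $\Lambda_0$-regular at scale $r$, even with $A/2$ in place of $A$.
\end{proposition}

We prove it in Section \ref{s:reset}. We may enlarge $\Lambda_0$ and $L_0$ freely, so we assume that the trivial weight is $\Lambda_0$-regular and that $\Lambda_0\le L_0^{\eps_0}$. Without tameness, we can still add a scale at the cost of a constant factor.

\begin{lemma}\label{l:plain}
If $L=r/t\ge L_0$, then every $\Lambda$-regular weight at scale $t$ has a $C\Lambda$-regular extension at scale $r$. The constant $C$ does not depend on $L$.
\end{lemma}
\begin{proof}
Apply Proposition \ref{p:reset} to the trivial weight on $V_t$. This gives $w$ and data $T^0,o^0,\varphi^0$ on the graph $V_t$. Put $T'=T^0T$ and $o'_v=o_{o^0_v}$. Since $w$ is $t$-smooth, (P), (M) and the first half of (D) follow by composing the corresponding properties of $w$ and $W$. For example,
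\[
|\nabla T'f|(v)^2\le\Lambda_0\sum_{u\in V_t\cap B(v,Ar/2)}w(u)|\nabla Tf|(u)^2\lesssim\Lambda\,\Gamma_{wW}(f)(B(v,Ar)).
\]
For (C), take $SF$ with $F=\max\{\varphi^0_{v'}:d(v,v')<3r\}$. By \eqref{e:ext} and \eqref{e:lc}, its energy is $\lesssim\Lambda\sum_uw(u)|\nabla F|(u)^2\lesssim\Lambda$.

Finally, let $\gamma$ be a $\tau$-path with endpoints at distance at least $Ar$. Cut it as in \eqref{e:len}, at points $y_0,\dots,y_k$. Join consecutive points $\pi_ty_i$ by \eqref{e:lc}. The resulting $t$-path has endpoints at distance at least $Ar/2$. Therefore $1\lesssim\sum_{i<k}w(y_i)^{1/a}\lesssim\Lambda\len_{wW}(\gamma)$.
\end{proof}

Property (T1) plays the role of the Whitney blending of \cite{EB26}. We propagate it by the classical device of selecting an annulus of small energy.

\begin{lemma}\label{l:tame}
Let $L=r/t\ge L_0$, and let $W$ be $\Lambda$-regular and $\Theta$-tame at scale $t$. Then every extension is $C(L^{-\kappa_0}\Theta+L^\zeta\Lambda^2)$-tame at scale $r$, where $\kappa_0=\min\{1,\eps_0/a\}$ and $\zeta=2n+(n+1)a$.
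\end{lemma}
\begin{proof}
For (T2), join $x$ to $o_{\pi_tx}$ at cost $L^{-\eps_0/a}\Theta$. Then continue to $o'_v$ at cost $\lesssim L^n\Lambda$, using \eqref{e:lc}, (D) and $w\le1$.

For (T1), fix $v$ and $f$. Put $\bar f=|f-T'f(v)|$ and $E=\Gamma_{wW}(f)(B(v,Ar))$. Choose $R\in[r,2r]$ such that the annulus $\{|d(v,\cdot)-R|\le2At\}$ has $\Gamma_{wW}(f)$-measure $\lesssim E/L$. Let
\[
G=\sum_{u\in V_t:\ |d(v,u)-R|\le4t}\bigl(g_u+|Tf(u)-T'f(v)|\,\varphi_u\bigr).
\]
By \eqref{e:lc}, (P) and the lower bound on $w$, each of these $u$ satisfies
\[
|Tf(u)-T'f(v)|^2\lesssim L^{n}\Lambda L^{(n+1)a}E.
\]
There are $\lesssim L^n$ terms, and their supports have bounded overlap. Hence
\[
\Gamma_{wW}(G)(X)\lesssim(\Theta/L+L^\zeta\Lambda^2)E.
\]
Put $g=\max\{G,\bar f\,1_{B(v,R)}\}$. We have $G\ge\bar f$ wherever $|d(v,\cdot)-R|\le3t$. So $g=G$ at both ends of every edge that leaves $B(v,R)$. It follows that $\Gamma_{wW}(g)(X)\le\Gamma_{wW}(G)(X)+E$, and $g$ has the required properties.
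\end{proof}

\section{Resetting the constants}\label{s:reset}

This section proves Proposition \ref{p:reset}. All statements hold for sufficiently large $L$, and implicit constants do not depend on $L$, $\tau$ or $W$. Put
\[
\omega=L^{-a'},\qquad R=r/(\log L)^2,\qquad I=\lfloor(\log L)^{3/2}\rfloor .
\]
Take the two networks of Lemma \ref{l:net} at scale $r$, and mark the second with primes. The factor $w$ will be raised along the first network and lowered along the second. Elsewhere it will equal $\omega$.

For each arm or link $K$, linear connectivity gives continua $K=K^0\subset K^1\subset\dots\subset K^I$ with
\[
B(K^i,4R)\subset K^{i+1}\subset B(K^i,5C_0R).
\]
We have $B(K^I,5R)\subset B(K,\delta r/4)$. So pairs that are separated in Lemma \ref{l:net} stay at distance at least $\delta r/2$ after these enlargements. We will twice use the following pigeonhole principle: a monotone sequence of $I$ numbers in $[L^{-C},L^C]$ has two consecutive terms within a factor $2$ of each other.

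For a set $U$ of diameter $\lesssim r$, apply $S$ to a cutoff function with Lipschitz constant $2/R$. By \eqref{e:ext}, we get $\chi_U:V_\tau\to[0,1]$, equal to $1$ on $B(U,2R)$ and to $0$ off $B(U,3R)$, with
\begin{equation}\label{e:chi}
\omega\,\Gamma_W(\chi_U)(X)\le C\omega L^{\eps_0}L^n(t/R)^2\le\tfrac12 .
\end{equation}

Define the seminorms
\[
[f]_U=\Bigl(\sum_{z\in V_t\cap U}\Gamma_W(f)(B(z,At))^{p/2}\Bigr)^{1/p}.
\]
By (P), $\|\nabla Tf\|_{p,U}\le L^{\eps_0/2}[f]_U$. Any two points $x,y$ of a continuum $K$ of diameter $\lesssim r$ are joined by a sequence of $\lesssim(r/R)^n$ points of $K$ with steps at most $R/(6A_1)$. So for $t\le R'\le\sqrt L\,t$, \eqref{e:av2} gives
\begin{equation}\label{e:along}
|(Tf)_{x,R'}-(Tf)_{y,R'}|\lesssim(\log L)^{2n}(t/R')^\eps L^{\eps_0/2}\,[f]_{B(K,R/2)} .
\end{equation}

A \emph{peak over $U$} is a $t$-smooth function $b$ such that $b(x)\le L^{-\eps_0}e^{-d(x,U)/t}$ and $M_{bW}(X)\le1$. Note that $b<\omega$ off $B(U,R/2)$. The next lemma turns an estimate with exponent $p$ into a weighted quadratic estimate.

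\begin{lemma}\label{l:lin}
Let $\Phi$ be a linear functional with $|\Phi(f)|\le\eta[f]_U$ for all $f$, where $0<\eta\le L^{-\eps_2}$ and $V_t\cap U\ne\emptyset$. Then there is a peak $b$ over $U$ such that $\|b\|_{\ell^s(V_t)}\lesssim\eta^2$ and
\[
\Phi(f)^2\le\Gamma_{bW}(f)(B(U,At))\quad\text{for all }f.
\]
\end{lemma}
\begin{proof}
Put $q=p/(p-1)$ and $E_z=\Gamma_W(f)(B(z,At))$. Apply the Hahn--Banach theorem in the $\ell^p$ sum of the seminorms $E_z^{1/2}$, $z\in V_t\cap U$. It gives numbers $j_z>0$, independent of $f$, with $\|j\|_q\le2\eta$ and $|\Phi(f)|\le\sum_zj_zE_z^{1/2}$. By the Cauchy--Schwarz inequality,
\[
\Phi(f)^2\le\sum_zk_zE_z,\qquad\text{where }k_z=\|j\|_q^q\,j_z^{2-q}.
\]
Since $(2-q)s=q$, we have $\|k\|_s=\|j\|_q^2$. Put $b(x)=C\max_zk_ze^{-d(x,z)/t}$, with $C$ large enough to absorb $e^A$ and the overlap of the balls $B(z,At)$. By \eqref{e:n}, $\|b\|_{\ell^s(V_t)}\lesssim\eta^2$. By \eqref{e:mass} and $\eps_0\le\eps_2$, the function $b$ is a peak.
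\end{proof}

\begin{proof}[Proof of Proposition \ref{p:reset}]
\emph{Step 1: links of conductance one.}
Fix an edge $e=uv$ of $V_r$, and points $y\in Y_{uv}\cap Z_e$ and $y'\in Y_{vu}\cap Z_e$. Let
\[
\Phi(f)=(Tf)_{y,\sqrt Lt}-(Tf)_{y',\sqrt Lt}.
\]
By \eqref{e:along}, Lemma \ref{l:lin} applies with $\eta=L^{-\eps/4}$. It gives a peak $b_e$ over $B(Z_e,R/2)$. For $\lambda\in[\omega,1]$ and $1\le i\le I$, let $\mathcal C_i(\lambda)$ be the minimum of
\[
\Gamma_{(\omega\vee\lambda b_e)W}(f)(B(Z_e,4R))
\]
over all $f$ equal to $1$ on $Y_{uv}^i$ and to $0$ on $Y_{vu}^i$. It is non-decreasing in $i$ and $\lambda$. Also $\mathcal C_i(\lambda)/\lambda$ is non-increasing in $\lambda$, so $\mathcal C_i$ is continuous. Every competitor has $\Phi(f)=1$, so $\mathcal C_i(1)\ge1$. By \eqref{e:chi}, $\mathcal C_i(\omega)\le1/2$.

Let $\lambda_i$ be the least solution of $\mathcal C_i(\lambda)=1$. These numbers do not increase with $i$. Choose $i<I$ with $\lambda_i\le2\lambda_{i+1}$. Then $\mathcal C_{i+1}(\lambda_i)\le2$. Set
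\[
\hat Y_{uv}=Y^i_{uv},\quad \hat Y_{vu}=Y^i_{vu},\quad w_e=\omega\vee\lambda_ib_e,\quad E_e(f)=\Gamma_{w_eW}(f)(B(Z_e,4R)).
\]
A minimizer for the index $i+1$ gives functions $h_{uv}=1-h_{vu}$ with values in $[0,1]$ such that
\begin{equation}\label{e:h}
h_{uv}=1\text{ on }B(\hat Y_{uv},4R),\qquad h_{uv}=0\text{ on }B(\hat Y_{vu},4R),\qquad E_e(h_{uv})\le2 .
\end{equation}
Now let $h$ be a minimizer for the index $i$, with values in $[0,1]$. For the associated bilinear form, $E_e(h,1_{\{x\}})$ is non-negative on $\hat Y_{uv}$, non-positive on $\hat Y_{vu}$, and zero elsewhere. Also $E_e(h,h)=1$ and $E_e(h,1)=0$. Hence $E_e(h,f)=\nu_{uv}(f)-\nu_{vu}(f)$, where $\nu_{uv}$ and $\nu_{vu}$ are probability measures on $V_\tau\cap\hat Y_{uv}$ and $V_\tau\cap\hat Y_{vu}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{e:nu}
|\nu_{uv}(f)-\nu_{vu}(f)|^2\le E_e(f).
\end{equation}

\emph{Step 2: the arms.}
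Put $R_1=L^{\eps_1/(2n)}t$, and define $T'f(u)=(Tf)_{x_u,R_1}$. Write $\nu=\nu_{uv}$ and $U=B(\hat Y_{uv},R/2)$. We claim that
\begin{equation}\label{e:arm}
|\nu(f)-T'f(u)|\le L^{-\eps_2}[f]_U .
\end{equation}
By \eqref{e:nu}, $\nu(g)^2\le\Gamma_{w_eW}(g)(X)$ for every $g$ that vanishes off $U$. Moreover,
\[
\|w_e\|_{s,U}\lesssim L^{n/s-a'}+L^{-\eps/2}\lesssim L^{-4\eps_1}.
\]
First take $g=\sum_zg_z$, where $z$ runs over $V_t\cap B(\hat Y_{uv},t)$ and $g_z$ is given by (T1). The exponents $s$ and $p/2$ are conjugate, so
\begin{equation}\label{e:arm1}
\begin{split}
\Bigl(\int|f-(Tf)\circ\pi_t|\,d\nu\Bigr)^2\le\nu(g)^2
&\lesssim L^{\eps_0}\sum_zw_e(z)\Gamma_W(f)(B(z,At))\\
&\lesssim L^{-3\eps_1}[f]_U^2 .
\end{split}
\end{equation}
Next take $g=\varphi_z$. This gives $\nu(B(z,t))\le L^{-\eps_1}$ for all $z\in V_t$. Hence every ball of radius $A_1R_1$ has $\nu$-measure $\lesssim L^{-\eps_1/2}$. By \eqref{e:av1} and \eqref{e:jensen},
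\begin{equation}\label{e:arm2}
\int|Tf(\pi_tx)-(Tf)_{x,R_1}|\,\nu(dx)\lesssim L^{-\eps_1/(2p)+\eps_0/2}[f]_U .
\end{equation}
Finally, for $x\in\hat Y_{uv}$, \eqref{e:along} gives
\begin{equation}\label{e:arm3}
|(Tf)_{x,R_1}-T'f(u)|\lesssim(\log L)^{2n}L^{-2\eps_2+\eps_0/2}[f]_U .
\end{equation}
Since $\eps_1/(2p)\ge2\eps_2$ and $\eps_0\le\eps_2$, the bounds \eqref{e:arm1}--\eqref{e:arm3} prove \eqref{e:arm}. Lemma \ref{l:lin} now gives a peak $b_{u,v}$ over $U$ with
\begin{equation}\label{e:arm4}
|\nu_{uv}(f)-T'f(u)|^2\le\Gamma_{b_{u,v}W}(f)(B(\hat Y_{uv},R)).
\end{equation}

\emph{Step 3: mass.}
For $u\in V_r$, let $b_u(x)=\lambda_u\exp(-d(x,B(x_u,R/2))/t)$, where $\lambda_u$ is determined by $M_{b_uW}(X)=1$. By connectedness, $B(x_u,R/2)$ contains $\gtrsim R/t$ disjoint balls $B(z,At)$ with $z\in V_t$. So $M_W(B(x_u,R/2))\ge L^{1/2}$ and $\lambda_u\le L^{-1/(2s)}$. Thus $b_u$ is a peak over $B(x_u,R/2)$. By \eqref{e:mass} and the exponential decay of $b_u$,
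\begin{equation}\label{e:bump}
M_{b_uW}(B(x_u,R))\ge\tfrac12 .
\end{equation}
Let $w^+$ be the maximum of all the functions $w_e$, $b_{u,v}$ and $b_u$.

\emph{Step 4: links of length one.}
We turn to the second network. For $e=uv$ and $1\le i\le I$, let $\Delta_i$ be the least value of $\len_W$ on $\tau$-paths in $(Z'_e)^i$ from $(Y'_{uv})^i$ to $(Y'_{vu})^i$. Then
\[
L^{1-\eps_0}\lesssim\Delta_i\lesssim L^{n+\eps_0}.
\]
The lower bound is \eqref{e:len}. The upper bound follows by applying (D) along a $t$-path in $\pi_t(Z'_e)$. The numbers $\Delta_i$ do not increase with $i$, so we can choose $i<I$ with $\Delta_{i+1}\ge\Delta_i/2$. Write $\Delta_e=\Delta_i$. Denote the three sets with index $i$ by $\hat Y'_{uv},\hat Y'_{vu},\hat Z'_e$, and those with index $i+1$ by $\check Y'_{uv},\check Y'_{vu},\check Z'_e$. We have $L^{-(n+1)a}\le\Delta_e^{-a}\le\omega$. Define
\[
w(x)=\min\Bigl\{w^+(x),\ \min_e\Delta_e^{-a}e^{d(x,\hat Z'_e)/t},\ \min_{u\sim v}L^{-(n+1)a}e^{d(x,\hat Y'_{uv})/t}\Bigr\},
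\]
and put $o'_u=o_{\pi_tx'_u}$. Maxima and minima of $t$-smooth functions are $t$-smooth, so $(wW,T',o')$ is an extension. Each exponential term in the minimum exceeds $1$ at distance $R$ or more from its set. In particular, $w=w^+$ within distance $\delta r/4$ of the first network.

\emph{Step 5: verification of \textup{(P)}, \textup{(M)} and \textup{(C)}.}
Property (P) follows from \eqref{e:nu} and \eqref{e:arm4}. The lower bound in (M) follows from \eqref{e:bump}. For the upper bound, note that only boundedly many peaks exceed $\omega$ somewhere in $B(v,Ar)$, and each has mass at most $1$. Also $M_{\omega W}(B(v,Ar))\lesssim L^{\eps_0+n-a's}\le1$.

For (C), fix $v_0\in V_r$ and let $V'=V_r\cap B(v_0,(A_2+2)r)$. Let $U$ be the union of $B(v_0,r)$, the sets $\hat Y_{uv}$ with $u\in V'$, and the links $Z_{uv}$ with $u,v\in V'$. Put
\[
\varphi=\max\Bigl\{\chi_U,\ \max_{u\in V',\,v\notin V',\,u\sim v}\min\{h_{uv},\chi_{Z_{uv}}\}\Bigr\}.
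\]
This formula has boundedly many terms. The function $\varphi$ is $1$ on $B(v_0,r)$ and vanishes off $B(v_0,Ar/2)$. We estimate its energy at $x\in V_\tau$ in three cases, using the separation of the network.

Suppose that $x\in B(\hat Y_{uv},R)$ for some arm. If $u\in V'$, then $\chi_U=1$ at $x$ and its neighbors. If $u\notin V'$, the only term that could be non-zero at these points is the one containing $h_{vu}$, and it vanishes there by \eqref{e:h}. In both cases $|\nabla\varphi|(x)=0$.

Suppose next that $x$ is in none of these sets, but $x\in B(Z_e,R)$ with $e=uv$. Then $w(x)\le w_e(x)$. If both or neither of $u,v$ lie in $V'$, then $|\nabla\varphi|(x)=0$. If $u\in V'$ and $v\notin V'$, then $\varphi=h_{uv}$ at $x$ and its neighbors. Indeed, at these points $\chi_{Z_e}=1$, and $\chi_U$ can be non-zero only in $B(\hat Y_{uv},3R)$, where $h_{uv}=1$. By \eqref{e:h}, each such link contributes at most $2$.

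At all other points, $w\le\omega$. There we bound $|\nabla\varphi|^2$ by
\[
|\nabla\chi_U|^2+\sum_{u\in V',\,v\notin V',\,u\sim v}\bigl(|\nabla\chi_{Z_{uv}}|^2+|\nabla h_{uv}|^21_{B(Z_{uv},4R)}\bigr).
\]
The total contribution is bounded, by \eqref{e:chi}, \eqref{e:h} and $\omega\le w_e$. This proves (C).

\emph{Step 6: verification of \textup{(D)}.}
For $e=uv$, a path that attains $\Delta_e$ has $\len_{wW}\le1$. We join its first vertex to $o'_u$ by using (T2), and then (D) along a $t$-path in $\pi_t(\hat Y'_{uv})$. This connection stays within distance $(A+1)t$ of $\hat Y'_{uv}$, where $w^{1/a}\lesssim L^{-n-1}$. So it costs $\lesssim L^{-n-1}L^{n+\eps_0}$. Doing the same at the other end proves the first half of (D).

Now let $\gamma$ be a $\tau$-path with endpoints at distance at least $Ar/2$. Suppose that some vertex of $\gamma$ is at distance at least $3R$ from all the sets $\hat Y'_{uv}$ and $\hat Z'_e$. Then $\gamma$ has a subpath on which $w\ge\omega$ and whose endpoints are at least $R$ apart. By \eqref{e:len},
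\[
\len_{wW}(\gamma)\gtrsim L^{-a'/a}L^{-\eps_0}R/t\ge1 .
\]

Otherwise, put $H_u=\bigcup_v\check Y'_{uv}$. These sets are pairwise at distance at least $\delta r/2$. A vertex of $\gamma$ outside all of them is at distance at least $4R$ from every $\hat Y'_{uv}$. So it is within $3R$ of exactly one $\hat Z'_e$. Along a maximal run of such vertices, the edge $e=uv$ stays the same. The vertices of $\gamma$ next to the run lie in $\check Y'_{uv}\cup\check Y'_{vu}$.

If $\gamma$ met at most one of the sets $H_u$, its diameter would therefore be at most $2(A_2+1)r<Ar/2$. So it meets two of them, and some run leads from $\check Y'_{uv}$ to $\check Y'_{vu}$. This run and its two adjacent vertices lie in $\check Z'_e$. They are at distance at least $R$ from all the sets $\hat Y',\hat Z'$ other than $\hat Z'_e$. Hence $w\ge\Delta_e^{-a}$ on them, and $\len_{wW}(\gamma)\ge\Delta_{i+1}/\Delta_i\ge1/2$.
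\end{proof}

\section{From weights to diffusions}\label{s:limit}

\begin{theorem}\label{t:exist}
Let $X$ be $p$-thick with $p>2$, let $n$ satisfy \eqref{e:n}, and let $a>n-2$. Then the pair
\[
\alpha=as=\frac{ap}{p-2},\qquad\beta=\alpha-a=\frac{2a}{p-2}
\]
is realized on $(X,d)$.
\end{theorem}

Note that $2\alpha/\beta=p$, and that $\beta>2$ because $p<n$. We use the following theorem of Eriksson-Bique \cite[Theorem 1.1]{EB26}, which builds on \cite{GHL,BGK}. The H\"older estimate is the standard consequence of the parabolic Harnack inequality \cite{BGK}. The proofs of these results are quantitative, and we state them in that form.

\begin{theorem}\label{t:EB}
Let $\beta\ge2$, and let $(Y,\theta,m,\mathcal E,\mathcal F)$ be a compact MMD space satisfying \textup{(VD)} and $\mathrm{PI}(r^\beta)$. Suppose that every ball $B$ of radius $r$ has a continuous cutoff function for $B\subset2B$ with energy at most $Cm(B)r^{-\beta}$. Then there is a continuous heat kernel that satisfies the upper bound in \eqref{e:HK}, the lower bound in \eqref{e:HK} for $\theta(x,y)\le ct^{1/\beta}$, and
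\[
|p_t(x,y)-p_t(x,y')|\le\frac{C'}{m(B_\theta(x,t^{1/\beta}))}\Bigl(\frac{\theta(y,y')}{t^{1/\beta}}\Bigr)^{c}.
\]
The positive constants in the conclusion depend only on those in the hypotheses. Conversely, \textup{(VD)} and \eqref{e:HK} imply $\mathrm{PI}(r^\beta)$ and $\mathrm{cap}(r^\beta)_\le$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:exist}]
\emph{Step 1: iteration.}
Choose integers $J\ge(\zeta+1)/\eps_0$ and $K\ge J(\zeta+1)/\kappa_0$, and then a large number $L$. Put $r_0=1/2$. Let $r_k/r_{k+1}$ be $L^J$ if $K+1$ divides $k$, and $L$ otherwise. Let $N$ be a multiple of $K+1$, put $\tau=r_N$, and let $W_N$ be the trivial weight. We construct successive extensions $W_k=w_kW_{k+1}$ at the scales $r_k$, for $k=N-1,\dots,0$.

Suppose that $k>0$ is a multiple of $K+1$, and that $W_k$ is $\Lambda_0$-regular and $L^{J(\zeta+1)}$-tame. This is true for $k=N$. Apply Lemma \ref{l:plain} $K$ times. The weights obtained are $C_K$-regular, with $C_K$ independent of $L$. By Lemma \ref{l:tame}, the tameness constant of the last one is at most
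\[
C_K'\bigl(L^{J(\zeta+1)-K\kappa_0}+L^\zeta\bigr)\le L^{\zeta+1}\le(L^J)^{\eps_0}.
\]
So Proposition \ref{p:reset} applies with ratio $L^J$, and gives a $\Lambda_0$-regular weight $W_{k-K-1}$. By Lemma \ref{l:tame}, its tameness constant is at most $C(L^{\zeta+1}+L^{J\zeta}C_K^2)\le L^{J(\zeta+1)}$. This closes the induction.

We now fix $L$, also requiring $L>2A$ and $L^{\eps_0}\ge2$. From here on, implicit constants may depend on $L$, but not on $N$ or $k$. Every $W_k$ is regular and tame at scale $r_k$, with bounded constants. Let $T_k$ be its averaging operator.

\emph{Step 2: estimates on the graph.}
Put $W=W_0$ and $c_k=w_0\cdots w_{k-1}$, so that $W=c_kW_k$. The function $\log c_k$ is $(2/r_k)$-Lipschitz. Therefore
\begin{equation}\label{e:c}
c_k(x)\asymp c_k(y)\quad\text{if }d(x,y)\lesssim r_k,\qquad C^{-1}\le c_{k+1}/c_k\le1/2 .
\end{equation}
By (P), (C) and (M), for $k\le N$, $v\in V_{r_k}$ and $x\in X$,
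\begin{equation}\label{e:graph}
\begin{gathered}
|\nabla T_kf|(v)^2\lesssim c_k(v)^{-1}\Gamma_W(f)(B(v,Ar_k)),\\
\Gamma_W(\varphi_v)(X)\lesssim c_k(v),\qquad M_W(B(x,r_k))\asymp c_k(x)^s .
\end{gathered}
\end{equation}
For the lower bound on the mass, use (M) at level $k+1$, or the single point $\pi_\tau x$ if $k=N$.

Give the edge $e=xy$ of $V_\tau$ the length $l_e=W(x)^{1/a}+W(y)^{1/a}$, and let $\theta_N$ be the path metric. For $x\ne y$, let $k(x,y)$ be the largest $k$ with $d(x,y)\le r_k$, or $0$ if there is none. Then for distinct $x,y\in V_\tau$,
\begin{equation}\label{e:theta}
\theta_N(x,y)\asymp c_k(x)^{1/a},\qquad k=k(x,y).
\end{equation}
The upper bound follows from (T2), (D) and \eqref{e:lc} at level $k$. For the lower bound, apply (D) at level $k+2$ to an initial piece of a path from $x$ to $y$. If $k+2>N$, use its first edge instead.

Put $f_j=(T_jf)\circ\pi_{r_j}$, so that $f_N=f$ on $V_\tau$. Each value of $T_jf$ is a mean of nearby values of $T_{j+1}f$. So \eqref{e:lc} and \eqref{e:graph} give
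\[
|f_{j+1}(x)-f_j(x)|^2\lesssim c_j(x)^{-1}\Gamma_W(f)(B(x,Cr_j)).
\]
Let $B=B(z,3r_k)$ and $j\ge k$. Summing over balls of radius $r_j$ and using \eqref{e:c}, we get
\[
\int_B|f_{j+1}-f_j|^2\,dM_W\lesssim2^{-(j-k)(s-1)}c_k(z)^{s-1}\Gamma_W(f)(CB).
\]
Also $\osc(f_k;B)^2\lesssim c_k(z)^{-1}\Gamma_W(f)(CB)$. The triangle inequality in $L^2(B,M_W)$ now yields
\begin{equation}\label{e:PI}
\inf_{\lambda\in\mathbb R}\int_B|f-\lambda|^2\,dM_W\lesssim c_k(z)^{s-1}\Gamma_W(f)(CB).
\end{equation}

\emph{Step 3: cable systems.}
Form a space $X_N$ by replacing each edge $e$ of $V_\tau$ with a copy of $[0,1]$. On this copy use the measure $l_e^\alpha\,d\xi$ and the energy $l_e^a\int|f'|^2\,d\xi$. Extend $\theta_N$ to the largest metric that is at most $l_e|\xi-\xi'|^{2/\beta}$ on each edge. Since $\beta>2$, distances between vertices do not change. We obtain an MMD space, whose measure we call $m_N$. We check that it satisfies the hypotheses of Theorem \ref{t:EB} uniformly in $N$.

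Consider a ball of radius $\varrho$ centered on an edge $e$ with endpoint $x$. The diameter of $X_N$ is comparable to $1$, so we may assume that $\varrho\lesssim1$. Degrees are bounded, and adjacent edges have comparable lengths. If $\varrho\lesssim l_e$, the ball meets boundedly many edges. It is then comparable to a ball of radius $h=(\varrho/l_e)^{\beta/2}$ in the cable system with unit edges. So its measure is $\asymp l_e^\alpha h$, and its Poincar\'e constant is $\lesssim l_e^{\alpha-a}h^2=\varrho^\beta$. A piecewise linear cutoff has energy $\lesssim l_e^a/h=l_e^\alpha h\varrho^{-\beta}$.

If $\varrho/l_e$ is large, choose $k\le N$ with $c_k(x)^{1/a}\asymp\varrho$. By \eqref{e:c} and \eqref{e:theta}, the set of vertices in the ball lies between two $d$-balls about $x$ of radii $\asymp r_k$. Every edge near it has length $\lesssim\varrho$. By \eqref{e:graph}, the ball has measure $\asymp c_k(x)^s\asymp\varrho^\alpha$. The Poincar\'e inequality with constant $c_k(x)^{s-1}\asymp\varrho^\beta$ follows from \eqref{e:PI} and the one-dimensional inequality on each edge. For the cutoff, cover the endpoints of all edges that meet the ball by boundedly many balls $B(v,r_{k+j})$, $v\in V_{r_{k+j}}$, where $j$ is a large constant. We have $k+j\le N$ because $\varrho/l_e$ is large. Take the maximum of the corresponding functions $\varphi_v$ and interpolate linearly. This function vanishes off the doubled ball by \eqref{e:theta}, and its energy is $\lesssim c_k(x)\asymp\varrho^{\alpha-\beta}$.

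The two volume estimates agree when $\varrho\asymp l_e$, so (VD) holds as well. Let $p^N_t$ be the heat kernel given by Theorem \ref{t:EB}.

\emph{Step 4: the limit.}
The factors $w_k$ depend on $N$. By the Arzel\`a--Ascoli theorem, along a subsequence $N\to\infty$ each of them converges uniformly. We keep the notation $c_k$ for the limiting products, which satisfy \eqref{e:c}. By \eqref{e:c} and \eqref{e:theta}, the functions $\theta_N(\pi_{r_N}x,\pi_{r_N}y)$ on $X\times X$ are equicontinuous up to errors that tend to zero. Along a further subsequence they converge uniformly to a metric $\theta$ with
\[
\theta(x,y)\asymp c_{k(x,y)}(x)^{1/a}.
\]
By \eqref{e:c}, $\theta\in\mathcal J(X,d)$. The edges of $X_N$ have length $\lesssim2^{-N/a}$, so $\theta$ has approximate midpoints. By compactness it is geodesic.

Push $m_N$ forward to $X$ by sending each point to a nearest endpoint of its edge, and let $m$ be a weak subsequential limit. Then $m(B(x,r_k))\asymp c_k(x)^s$. So $m$ is Ahlfors $\alpha$-regular for $\theta$.

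It remains to take the limit of the heat kernels; compare \cite{Che}. For $t$ bounded away from zero, Theorem \ref{t:EB} gives uniform bounds and uniform H\"older continuity in space. The spectral theorem gives
\[
|\partial_tp^N_t(x,y)|\lesssim t^{-1}\bigl(p^N_{t/2}(x,x)\,p^N_{t/2}(y,y)\bigr)^{1/2}.
\]
So a subsequence of $p_t^N(\pi_{r_N}x,\pi_{r_N}y)$ converges locally uniformly on $(0,\infty)\times X\times X$ to a continuous function $p_t(x,y)$. Symmetry, the semigroup identity and $\int p_t(x,\cdot)\,dm=1$ pass to the limit. So do the upper bound and the near-diagonal lower bound. The usual chaining along geodesics \cite{Bar98} then gives the full lower bound in \eqref{e:HK}.

The upper bound implies that for every $\eta>0$,
\[
\sup_x\frac1t\int_{\theta(x,y)>\eta}p_t(x,y)\,m(dy)\to0\quad\text{as }t\to0 .
\]
Hence $p_t$ defines a symmetric conservative Feller semigroup $(P_t)$, and its Dirichlet form is strongly local. The functions $P_tf$ with $f\in C(X)$ and $t>0$ span a subspace that is dense both in $C(X)$ and in the domain of the form. So the form is regular.
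\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Choose an Ahlfors $n$-regular metric $d'\in\mathcal J(X,d)$ of diameter $1$, with $n<\alpha-\beta+2$. It satisfies \eqref{e:n} with this $n$. We first show that $(X,d')$ is $(2\alpha/\beta)$-thick.

Choose $p'$ with $2\alpha/\beta<p'<Q_*(X,d)$. Theorem \ref{t:exist}, applied to $(X,d)$ with a large value of $a$, realizes a pair $(\alpha',\beta')$ with $2\alpha'/\beta'=p'$. By the last part of Theorem \ref{t:EB}, the resulting space satisfies the hypotheses of Theorem \ref{t:nec} with $d_s=p'$. Its metric belongs to $\mathcal J(X,d')$, so $Q_*(X,d')\ge p'$.

We can therefore apply Theorem \ref{t:exist} to $(X,d')$, with $p=2\alpha/\beta$ and $a=\alpha-\beta>n-2$.
\end{proof}

\section{Applications}\label{s:app}

\begin{proof}[Proof of Corollary \ref{c:char}]
Assume (a). Let $r=d(x,y)$ and $t\le\eta r/2$. Let $\rho$ be admissible for $(B(x,\eta r),B(y,\eta r);U)$, where $U=B(x,2A_1r)$. For $p>2$, Proposition \ref{p:pencil} with exponent $2$ and H\"older's inequality give
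\[
1\lesssim_\eta(t/r)^\eps\|\rho\|_{2,U}\lesssim(t/r)^{\eps-n(1/2-1/p)}\|\rho\|_{p,U}.
\]
Thus $X$ is $p$-thick for $p$ close to $2$, and $Q_*>2$. Theorem \ref{t:main} now realizes every spectral dimension in $(2,Q_*)$, which gives (b). Theorem \ref{t:EB} shows that (b) implies (c). Theorem \ref{t:nec} shows that (c) implies (a), and that no spectral dimension larger than $Q_*$ occurs.
\end{proof}

We recall the combinatorial Loewner property \cite{BK,EB24}. For $E\subset X$ and $\rho:V_t\to[0,\infty)$, let $L_\rho(E)$ be the sum of $\rho(v)$ over the balls $B(v,t)$ that meet $E$. The $Q$-modulus at scale $t$ of a family of curves is the minimum of $\sum\rho^Q$ over those $\rho$ with $L_\rho\ge1$ on the family.

\begin{definition}[Combinatorial Loewner property]
Let $Q>1$. An arcwise connected space $X$ is \emph{combinatorially $Q$-Loewner} if there are positive increasing functions $\phi,\psi$ on $(0,\infty)$, with $\psi(0+)=0$, such that the following hold at every scale $t$.
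\begin{enumerate}
\item[(i)] If $E,F$ are disjoint continua of diameter at least $t$, then the curves joining them have $Q$-modulus at least $\phi(\min\{\diam E,\diam F\}/d(E,F))$.
\item[(ii)] If $t\le r\le R/2$, then the curves joining $B(x,r)$ to $X\setminus B(x,R)$ have $Q$-modulus at most $\psi(r/R)$.
\end{enumerate}
\end{definition}

Such a space is linearly connected \cite{BK} and satisfies $\ARC(X,d)=Q$ \cite{EB24}.

\begin{proof}[Proof of Corollary \ref{c:clp}]
By Theorems \ref{t:nec} and \ref{t:main}, it suffices to show that $X$ is $p$-thick for $1<p<Q$.

Conditions (i) and (ii) and the subadditivity of modulus have the following consequence. For each $C$ there is $C'$ such that, for any $\sigma:V_t\to[0,\infty)$, any two disjoint continua in $B(z,CR)$ of diameter at least $R\ge t$ are joined by a curve in $B(z,C'R)$ with $L_\sigma\le C'\|\sigma\|_Q$.

Let $r=d(x,y)$, let $R$ be a small fixed multiple of $\eta r$, and let $t\le R$. Join $x$ to $y$ by $\lesssim\eta^{-n}$ points $x_j\in B(x,C_0r)$, with steps at most $R$. Since $X$ is a continuum, each ball $B(x_j,5R)$ contains two continua of diameter at least $R$ at mutual distance at least $R$. Joining them gives a curve $\gamma_j$ near $x_j$ with diameter at least $R$ and $L_\sigma(\gamma_j)\lesssim\|\sigma\|_Q$. If $\gamma_j$ and $\gamma_{j+1}$ are disjoint, join them in the same way. We obtain a curve $\gamma$ in $B(x,(C_0+1)r)$ from $B(x,\eta r/2)$ to $B(y,\eta r/2)$ with
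\begin{equation}\label{e:clp}
L_\sigma(\gamma)\lesssim_\eta\|\sigma\|_Q .
\end{equation}

Now let $\rho:V_t\to[0,\infty)$ satisfy $\sum\rho^p\le M$, and let $\lambda>0$. For each $v$ with $\rho(v)>\lambda$, let $\rho_v$ be optimal for the curves that join $B(v,t)$ to $X\setminus B(v,r/8)$. Put $\sigma=\rho1_{\{\rho\le\lambda\}}+\sum_v\rho_v$. By (ii),
\[
\|\sigma\|_Q\le(\lambda^{Q-p}M)^{1/Q}+M\lambda^{-p}\psi(8t/r)^{1/Q}.
\]
Take $\lambda$ small and then $t/r$ small, depending only on $\eta$ and $M$. Then the curve in \eqref{e:clp} has $L_\sigma(\gamma)<1$. Its diameter is at least $r/2$, so it meets no ball $B(v,t)$ with $\rho(v)>\lambda$. Hence $L_\rho(\gamma)<1$.

The centers of the balls that meet $\gamma$ contain a self-avoiding $t$-path from $B(x,\eta r)$ to $B(y,\eta r)$ in $B(x,(C_0+2)r)$. So $\rho$ is not admissible, and $X$ is $p$-thick with $A_0=C_0+2$.
\end{proof}

\begin{thebibliography}{Bar04}

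\bibitem[AEB]{AEB} R. Anttila and S. Eriksson-Bique, \emph{On constructions of fractal spaces using replacement and the combinatorial Loewner property}, preprint, 2024.

\bibitem[Bar98]{Bar98} M. T. Barlow, \emph{Diffusions on fractals}, Lecture Notes in Math. 1690, Springer, 1998, 1--121.

\bibitem[Bar04]{Bar04} M. T. Barlow, \emph{Which values of the volume growth and escape time exponent are possible for a graph?}, Rev. Mat. Iberoam. 20 (2004), 1--31.

\bibitem[BB]{BB} M. T. Barlow and R. F. Bass, \emph{Brownian motion and harmonic analysis on Sierpinski carpets}, Canad. J. Math. 51 (1999), 673--744.

\bibitem[BGK]{BGK} M. T. Barlow, A. Grigor'yan and T. Kumagai, \emph{On the equivalence of parabolic Harnack inequalities and heat kernel estimates}, J. Math. Soc. Japan 64 (2012), 1091--1146.

\bibitem[BP]{BP} M. T. Barlow and E. A. Perkins, \emph{Brownian motion on the Sierpi\'nski gasket}, Probab. Theory Related Fields 79 (1988), 543--623.

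\bibitem[BoK]{BoK} M. Bonk and B. Kleiner, \emph{Conformal dimension and Gromov hyperbolic groups with $2$-sphere boundary}, Geom. Topol. 9 (2005), 219--246.

\bibitem[BK]{BK} M. Bourdon and B. Kleiner, \emph{Combinatorial modulus, the combinatorial Loewner property, and Coxeter groups}, Groups Geom. Dyn. 7 (2013), 39--107.

\bibitem[Car]{Car} M. Carrasco Piaggio, \emph{On the conformal gauge of a compact metric space}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013), 495--548.

\bibitem[Che]{Che} A. Chen, \emph{Stability of heat kernel bounds under pointed Gromov--Hausdorff convergence}, arXiv:2411.19047.

\bibitem[EL]{EL} P. Erd\H{o}s and L. Lov\'asz, \emph{Problems and results on $3$-chromatic hypergraphs and some related questions}, Infinite and finite sets, Vol. II, North-Holland, 1975, 609--627.

\bibitem[EB24]{EB24} S. Eriksson-Bique, \emph{Equality of different definitions of conformal dimension for quasiself-similar and CLP spaces}, arXiv:2309.11447.

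\bibitem[EB26]{EB26} S. Eriksson-Bique, \emph{On the resistance conjecture}, arXiv:2602.05477.

\bibitem[FOT]{FOT} M. Fukushima, Y. Oshima and M. Takeda, \emph{Dirichlet forms and symmetric Markov processes}, 2nd ed., de Gruyter, 2011.

\bibitem[GHL]{GHL} A. Grigor'yan, J. Hu and K.-S. Lau, \emph{Generalized capacity, Harnack inequality and heat kernels of Dirichlet forms on metric measure spaces}, J. Math. Soc. Japan 67 (2015), 1485--1549.

\bibitem[Hei]{Hei} J. Heinonen, \emph{Lectures on analysis on metric spaces}, Springer, 2001.

\bibitem[JM]{JM} T. Jaschek and M. Murugan, \emph{Geometric implications of fast volume growth and capacity estimates}, arXiv preprint, 2020.

\bibitem[KM]{KM} N. Kajino and M. Murugan, \emph{On the conformal walk dimension: quasisymmetric uniformization for symmetric diffusions}, Invent. Math. 231 (2023), 263--405.

\bibitem[KL]{KL} S. Keith and T. Laakso, \emph{Conformal Assouad dimension and modulus}, Geom. Funct. Anal. 14 (2004), 1278--1321.

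\bibitem[Kig20]{Kig20} J. Kigami, \emph{Geometry and analysis of metric spaces via weighted partitions}, Lecture Notes in Math. 2265, Springer, 2020.

\bibitem[Kig23]{Kig23} J. Kigami, \emph{Conductive homogeneity of compact metric spaces and construction of $p$-energy}, Mem. Eur. Math. Soc. 5, 2023.

\bibitem[Kle]{Kle} B. Kleiner, \emph{The asymptotic geometry of negatively curved spaces: uniformization, geometrization and rigidity}, Proceedings of the ICM 2006, Vol. II, 743--768.

\bibitem[KZ]{KZ} S. Kusuoka and X. Y. Zhou, \emph{Dirichlet forms on fractals: Poincar\'e constant and resistance}, Probab. Theory Related Fields 93 (1992), 169--196.

\bibitem[Mac]{Mac} J. M. Mackay, \emph{Spaces and groups with conformal dimension greater than one}, Duke Math. J. 153 (2010), 211--227.

\bibitem[MT]{MT} J. M. Mackay and J. T. Tyson, \emph{Conformal dimension: theory and application}, Amer. Math. Soc., 2010.

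\bibitem[Mur]{Mur} M. Murugan, \emph{Diffusions and random walks with prescribed sub-Gaussian volume and escape time estimates}, preprint, 2024.

\bibitem[MS]{MS} M. Murugan and R. Shimizu, \emph{First-order Sobolev spaces, self-similar energies and energy measures on the Sierpi\'nski carpet}, Comm. Pure Appl. Math. 78 (2025).

\bibitem[Sas]{Sas} K. Sasaya, \emph{Ahlfors regular conformal dimension of metrics on infinite graphs and spectral dimension of the associated random walks}, arXiv:2009.03595.

\end{thebibliography}

\end{document}
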